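# Minimal surfaces bounded by two circles, and the genus-one case of Meeks' convex curve conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact connected minimal surface in $\mathbb R^3$ bounded by two circles in parallel planes is part of a catenoid or of a Riemann minimal example. No assumption is made on its genus. The corresponding theorem holds in $\mathbb H^2\times\mathbb R$. In $\mathbb S^2\times\mathbb R$, where it fails in positive genus, we prove it for all embedded annuli. We also prove that two smooth convex curves in parallel planes never bound a minimal surface of genus one.

## 1. Introduction

Let $M$ be $\mathbb H^2$, $\mathbb R^2$ or $\mathbb S^2$, of curvature $\kappa=-1,0,1$, and let $z$ be the height function on $M\times\mathbb R$. A *minimal surface bounded by* $\Gamma_0\cup\Gamma_1$ is a smooth minimal immersion $X$ of a compact surface $\Sigma$, orientable or not, that maps $\partial\Sigma$ diffeomorphically onto $\Gamma_0\cup\Gamma_1$. A *circle* is a geodesic circle.

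### Previous results

Shiffman [Sh] proved in 1956 that a minimal *annulus* in $\mathbb R^3$ bounded by two circles in parallel planes is foliated by circles. It is therefore part of a catenoid or of one of Riemann's examples. In 1978 Meeks conjectured that the topological hypothesis is superfluous, even for convex curves:

> A connected minimal surface bounded by two convex curves in parallel planes is an annulus.

The main known results are these.

- Schoen [Sc] proved the conjecture for boundaries with two common vertical planes of symmetry, such as coaxial circles.
- Meeks and White [MW] treated stable surfaces, and showed that the two curves bound at most two minimal annuli.
- Ros [R] proved it when one curve is a vertical translate of the other.
- Ekholm, White and Wienholtz [EWW] showed that the surface is always embedded.
- Traizet [Tr] treated planes *sufficiently close to each other*. In that regime he excluded genus one, and any fixed genus when the curves have a common line of symmetry.

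The case of two circles with different axes is singled out as open in [Tr, §1], and again in November 2026 in [Tk, §1.1].

Hauswirth [H] constructed and classified the minimal surfaces of $M\times\mathbb R$ foliated by horizontal curves of constant curvature. He extended Shiffman's theorem to embedded annuli in $M\times\mathbb R$ of *Morse index at most one*. Hauswirth, Kilian and Schmidt [HKS] proved, using integrable systems, that complete properly embedded minimal annuli in $\mathbb S^2\times\mathbb R$ are foliated by circles.

### New results

**Theorem A.** *Let $M=\mathbb R^2$ or $\mathbb H^2$, and let $\Gamma_0,\Gamma_1$ be circles in two distinct horizontal slices of $M\times\mathbb R$. Every connected minimal surface bounded by $\Gamma_0\cup\Gamma_1$ is an embedded annulus foliated by horizontal circles.*

This proves Meeks' conjecture for circles. With [MW], it determines all solutions of Plateau's problem for two circles in distinct parallel planes of $\mathbb R^3$. They are the pair of flat discs and at most two annuli, each a piece of a catenoid or of a Riemann example.

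**Theorem B.** *Two smooth convex Jordan curves in distinct parallel planes of $\mathbb R^3$ bound no connected minimal surface of genus one. The same holds for non-parallel planes, provided each curve lies strictly on one side of the plane of the other.*

Here there is no hypothesis on symmetry, stability or the distance between the planes.

**Theorem C.** *Every embedded minimal annulus in $\mathbb S^2\times\mathbb R$ bounded by circles in two distinct horizontal slices is foliated by horizontal circles.*

Theorems A and C remove the index hypothesis from the Main Theorem of [H] in all three geometries. The restriction to annuli in Theorem C is necessary: Hoffman, Traizet and White [HTW, Theorem 2] found embedded minimal surfaces of every positive genus bounded by two horizontal great circles.

We do not settle Meeks' conjecture for general convex curves in genus at least two.

### Methods

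Shiffman's Jacobi field has sign-changing poles at the critical points of the height, which obstructs its use in positive genus. For Theorem A we use instead a second-order quantity $J$ whose singularities all have the same sign. It satisfies a maximum principle and has a single-valued conjugate function. That conjugate turns out to be monotone around a closed curve, which forces $J\equiv0$.

For Theorem B we complete the Gauss map to a double cover of the sphere and compare the support function on its two sheets. Theorem C follows from a two-point maximum principle.

## 2. Structure equations

Realize $M$ in $\mathbb R^3$ as the hyperboloid, the plane $\{x_0=1\}$, or the unit sphere. Let $X=(F,z):\Sigma\to M\times\mathbb R$ be a connected minimal surface bounded by two circles in distinct slices.

The function $z$ is harmonic. Hence the interior of $\Sigma$ lies in the open slab between the slices, and $dz\ne0$ on $\partial\Sigma$ by Hopf's lemma. There are finitely many critical points of $z$. At each of them $\nabla z$ has index at most $-1$, with equality exactly when the point is nondegenerate. These indices sum to $\chi(\Sigma)$. Let $\Sigma^*$ be the complement of the critical set.

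Suppose that $\Sigma$ has a unit normal $N$. On $\Sigma^*$ write
$$N=\frac{n-S\,\partial_z}{C},\qquad C=\cosh\omega,\quad S=\sinh\omega,$$
where $n$ is a unit vector tangent to $M$. Let $\tau$ be the rotation of $n$ by $\pi/2$.

The tangent fields $C\tau$ and $Sn+\partial_z$ are orthogonal and have equal length, and $dz$ takes the values $0$ and $1$ on them. They are therefore the coordinate fields of local conformal coordinates $(\sigma,z)$, where $\sigma$ is a harmonic conjugate of $z$. In particular, derivatives in $\sigma$ and $z$ are globally defined on $\Sigma^*$.

Regarding $F,n,\tau$ as $\mathbb R^3$-valued functions, we have
$$
\begin{aligned}
F_\sigma&=C\tau, & n_\sigma&=\omega_z\tau, & \tau_\sigma&=-\omega_z n-\kappa CF,\\
F_z&=Sn, & n_z&=-\omega_\sigma\tau-\kappa SF, & \tau_z&=\omega_\sigma n.
\end{aligned}\tag{1}
$$
Indeed, the $n$-components of $\nabla_\sigma F_z=\nabla_zF_\sigma$ and of the harmonic map equation $\nabla_\sigma F_\sigma+\nabla_zF_z=0$ give $\nabla_zn=-\omega_\sigma\tau$ and $\nabla_\sigma n=\omega_z\tau$. The terms containing $\kappa$ come from the second fundamental form of $M$.

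The identity $n_{\sigma z}=n_{z\sigma}$ gives the sinh-Gordon equation of [H],
$$\omega_{\sigma\sigma}+\omega_{zz}+\kappa SC=0.\tag{2}$$
The level curves have geodesic curvature $k=\langle\nabla_\tau n,\tau\rangle=\omega_z/C$.

Define
$$Y=\omega_zF-Cn=C\,(kF-n).$$
Differentiating and using (1) and (2), we obtain
$$Y_\sigma=\omega_{\sigma z}F-\omega_\sigma F_z,\qquad Y_z=-\omega_{\sigma\sigma}F+\omega_\sigma F_\sigma.\tag{3}$$

If a level curve is a circle of radius $r$ and centre $o\in M\subset\mathbb R^3$, then $Y$ is a multiple of $o$ along it. For example, $kF-n=\pm o/r$ in $\mathbb R^2$, and $kF-n=\pm o/\sinh r$ in $\mathbb H^2$.

## 3. Reflection

In this section and the next, $M=\mathbb R^2$ or $\mathbb H^2$. Use global coordinates $(x,s)$ on $M$ given respectively by
$$(1,x,s)\qquad\text{or}\qquad(\cosh x\cosh s,\ \sinh x,\ \cosh x\sinh s).$$
After an isometry, both circles have their centres on $\{s=0\}$.

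The reflections $\rho_t:s\mapsto2t-s$ are isometries of $M\times\mathbb R$, and the surfaces $\{s=t\}$ are totally geodesic. Put $\pi(x,s,z)=(x,z)$. We also write $s$ and $\pi$ for their compositions with $X$.

The following lemma is Schoen's form of Alexandrov reflection [Sc]; see [NST] for the method in $\mathbb H^n\times\mathbb R$. We include a proof.

**Lemma 1.** *In the setting of Theorem A, $\Sigma$ is embedded and invariant under $\rho_0$. The projection $\pi$ is injective on $\Sigma^+=\Sigma\cap\{s\ge0\}$. The field $\partial_s$ is tangent to $\Sigma$ exactly along $\Sigma_0=\Sigma\cap\{s=0\}$.*

*Proof.* Let $\mathcal P\subset\Sigma\times\Sigma$ consist of the pairs $p\ne q$ with $\pi(p)=\pi(q)$, together with the pairs $(p,p)$ for which $\partial_s$ is tangent at $p$. This set is compact, because $\pi$ is locally injective wherever $\partial_s$ is not tangent. It contains interior pairs, as one sees by maximizing $x$ on a regular level curve.

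Set $m(p,q)=\frac12(s(p)+s(q))$. If a pair in $\mathcal P$ contains a boundary point, both points lie on the same circle, and $m=0$.

Suppose $m$ attains its maximum $T$ at an interior pair $(p,q)$. We show that $\rho_T$ maps an open piece of $\Sigma$ onto an open piece of $\Sigma$.

*Case 1: $\partial_s$ is not tangent at one of the points, say $p$.* Then $p\neq q$, and near $p$ the surface is a graph $s=f(x,z)$. For $q'$ near $q$, maximality gives $2T-s(q')\ge f(\pi(q'))$, with equality at $q$. So the reflected neighbourhood of $q$ touches the graph from one side. They coincide by the maximum principle.

*Case 2: $\partial_s$ is tangent at both points.* Then $(p,p),(q,q)\in\mathcal P$, so $s(p)=s(q)=T$. Near $p$ the surface is a graph $b_1=f(b_2,s)$, where $(b_1,b_2)$ are $(x,z)$ in some order. For $s>T$ we have $f_s\ne0$. Changing the sign of $b_1$ if necessary, assume $f_s<0$ there. Then
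$$f(b_2,T-t)-f(b_2,T+t)\ge0\qquad\text{for small }t\ge0.$$
Otherwise the intermediate value theorem would give $s'\in(T-t,T)$ with $f(b_2,s')=f(b_2,T+t)$, hence a pair with $m>T$. The displayed difference solves a linear elliptic equation and vanishes for $t=0$. Its $t$-derivative vanishes at $p$. By Hopf's lemma it vanishes identically.

In either case, analytic continuation in the open slab gives $\rho_T(X(\Sigma))=X(\Sigma)$. Thus $\rho_T\Gamma_0=\Gamma_0$, and $T=0$.

It follows that $\max m=0$, and likewise $\min m=0$. So $m\equiv0$. The maximum is then attained at interior pairs, and $X(\Sigma)$ is symmetric. We have also shown that $\partial_s$ can be tangent only on $\Sigma_0$, and that
$$p\ne q,\ \pi(p)=\pi(q)\quad\Longrightarrow\quad s(p)=-s(q).\tag{4}$$

Let $E\subset\Sigma_0$ be the set where $\partial_s$ is not tangent. Its complement in $\Sigma_0$ is open. At interior points this follows from the local symmetry in Case 2. At the four boundary points it holds because the image is locally a single symmetric sheet. So $E$ is a compact subset of the interior.

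Near a point of $E$ the surface is a graph $s=f(x,z)$, and the zero set of $f$ consists of one or more smooth arcs crossing transversally. If $E\neq\emptyset$, then $\pi(E)$ therefore contains a closed immersed curve in the open strip. Let $\Omega$ be a bounded component of the complement of that curve. The open set $\pi^{-1}(\Omega)\subset\Sigma$ is nonempty, and $s=0$ on its boundary by (4). This contradicts the maximum principle for the foliation $\{s=t\}$. Hence $E=\emptyset$.

Finally, by (4) a double point must have $s=0$, so both sheets through it are tangent to $\partial_s$. If they are transverse, they meet along a curve tangent to $\partial_s$. If they are tangent, they coincide locally or meet along at least two transverse arcs. In every case there are double points with $s\ne0$, which is impossible. So $\Sigma$ is embedded, and (4) shows that $\pi$ is injective on $\Sigma^+$. ∎

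## 4. Proof of Theorem A

### Step 1. The critical points of the height

By Lemma 1, $\Sigma_0$ is a compact one-manifold with four endpoints. It consists of two arcs and some number $g\ge0$ of closed curves.

The half $\Sigma^+$ is connected, being the quotient of $\Sigma$ by $\rho_0$. The map $\pi$ embeds it as a compact domain in a closed strip. Both boundary semicircles map into the boundary of the strip, so both lie on the outer boundary of this domain. Hence the two semicircles and the two arcs form a single closed curve $\gamma$. Consequently
$$\chi(\Sigma^+)=1-g,\qquad \chi(\Sigma)=2\chi(\Sigma^+)-2=-2g.$$

By symmetry, every critical point of $z|_{\Sigma_0}$ is a critical point of $z$ on $\Sigma$. Each closed curve of $\Sigma_0$ therefore carries at least two critical points of $z$. Since the indices sum to $-2g$, we conclude:

> The function $z$ has exactly $2g$ critical points. They are nondegenerate and lie on the closed curves of $\Sigma_0$. In particular $\gamma\subset\Sigma^*$.

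### Step 2. A conjugate pair of functions

Together with two horizontal discs, $\Sigma$ forms a closed embedded surface, so it is two-sided. Choose $N$ so that $\langle N,\partial_s\rangle>0$ on the connected set $\Sigma\cap\{s>0\}$.

Let $y$ be the last coordinate of the ambient $\mathbb R^3$. On $M$ it equals $s$ or $\cosh x\sinh s$. Write $y$ also for the function $y(F)$ on $\Sigma$, and define
$$J=y(Y)=C\,\bigl(ky-dy(n)\bigr),\qquad a=\frac{\omega_\sigma}{y}.$$

The reflection $\rho_0$ preserves $N$ and $z$, and reverses $\partial_\sigma$. Thus $\omega$ is even, while $y$, $\omega_\sigma$ and $J$ are odd. Since $dy\ne0$ along $\Sigma_0=\{y=0\}$, the function $a$ is smooth and single-valued on all of $\Sigma^*$.

Applying the linear function $y$ to (3) gives the key identity
$$J_\sigma=y^2a_z,\qquad J_z=-y^2a_\sigma.\tag{5}$$
In particular,
$$\operatorname{div}\,(y^{-2}\nabla J)=0\qquad\text{on }\{y>0\}.\tag{6}$$

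The function $J$ vanishes on $\Sigma_0\cap\Sigma^*$, and $dJ$ is divisible by $y^2$. Hence
$$J=y^3\tilde J,\qquad \tilde J\text{ smooth on }\Sigma^*.\tag{7}$$
Also $J=0$ on $\Gamma_0\cup\Gamma_1$, because there $Y$ is a multiple of the centre, which lies in $\{y=0\}$.

### Step 3. The sign of $J$ near a critical point

**Claim.** Near every critical point $p_0$ of $z$, we have $J<0$ on $\{y>0\}$.

Near $p_0$ the surface is a graph $z=\varphi$ over $M$. The functions $\xi=x-x(p_0)$ and $y$ are local coordinates on $M$, orthonormal at $p_0$. The graph is minimal and even in $y$, and $p_0$ is nondegenerate. Thus, with $r^2=\xi^2+y^2$,
$$\varphi=z(p_0)+\tfrac A2(\xi^2-y^2)+O(r^3),\qquad A\ne0.$$

We have $n=\varepsilon\nabla\varphi/|\nabla\varphi|$ for a fixed sign $\varepsilon$. Our choice of $N$ means that $\varepsilon\varphi_y>0$ for $y>0$. Therefore $\varepsilon A<0$.

Let $\nabla\varphi^\perp$ be the rotation of $\nabla\varphi$ by $\pi/2$. Since $k=\varepsilon\,\nabla^2\varphi(\tau,\tau)/|\nabla\varphi|$,
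$$G:=\frac{|\nabla\varphi|^3J}{C}=\varepsilon\Bigl[\,y\,\nabla^2\varphi(\nabla\varphi^\perp,\nabla\varphi^\perp)-|\nabla\varphi|^2\langle\nabla\varphi,\nabla y\rangle\Bigr].$$
The right side is smooth across $p_0$, with Taylor expansion
$$G=\varepsilon A^3\bigl[y(y^2-\xi^2)+y(\xi^2+y^2)\bigr]+O(r^4)=2\varepsilon A^3y^3+O(r^4).$$

By (7), the functions $G$, $G_y$ and $G_{yy}$ vanish on $\{y=0\}$ away from $p_0$. By continuity they also vanish at $p_0$. So $G=y^3\tilde G$ with $\tilde G$ smooth and $\tilde G(p_0)=2\varepsilon A^3<0$. This proves the claim.

### Step 4. Monotonicity around $\gamma$

The function $J$ is continuous on $\Sigma^+\cap\Sigma^*$ and vanishes on $\partial\Sigma^+\cap\Sigma^*$. It is nonpositive near the critical points. A positive supremum would therefore be attained in the interior of $\Sigma^+$, contradicting the strong maximum principle for (6). Hence
$$J\le0\qquad\text{on }\Sigma^+\cap\Sigma^*.$$

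Orient $\Sigma$ by $(\sigma,z)$. Along $\gamma$, let $\nu$ be the outward conormal of $\Sigma^+$, and let $\dot\gamma$ be the rotation of $\nu$ by $\pi/2$. Equation (5) says that $da=y^{-2}\,{*dJ}$.

On the two open semicircles, $J$ attains its maximum $0$. So
$$da(\dot\gamma)=y^{-2}\,\partial_\nu J\ge0.$$
On the two arcs we have $\tilde J\le0$ and $\partial_\nu y<0$. Letting $y\to0$ and using (7) gives
$$da(\dot\gamma)=3\tilde J\,\partial_\nu y\ge0.$$

Thus the continuous function $a$ is nondecreasing around the closed curve $\gamma$. It must be constant on $\gamma$. Hence $\partial_\nu J=0$ on the semicircles. Hopf's lemma and the strong maximum principle for (6) now give $J\equiv0$.

By Step 3, $z$ has no critical points. So $g=0$ and $\Sigma$ is an annulus. Finally, differentiate $ky=y(n)$ in $\sigma$ and use (1):
$$k_\sigma y+kC\,y(\tau)=\omega_z\,y(\tau).$$
Since $kC=\omega_z$, this gives $k_\sigma=0$. Every level curve is closed and has constant curvature, so it is a circle. ∎

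## 5. Proof of Theorem B

We use support functions of minimal surfaces, as in [RT]. We also use comparison with the eigenvalue $2$ of the sphere, as in [BdC, MW].

Let $\Sigma\subset\mathbb R^3$ be a connected minimal surface bounded by curves $\Gamma_i\subset\Pi_i$ as in the theorem. Let $e_i$ be the unit normal of the plane $\Pi_i$ pointing towards the other curve, and let $z_i$ be the corresponding signed distance to $\Pi_i$. Note that $e_0\ne e_1$. By the maximum principle,
$$z_i>0\quad\text{on }\Sigma\setminus\Gamma_i,\tag{8}$$
and $\Sigma$ is transverse to $\Pi_i$ along $\Gamma_i$.

By [EWW, §1], the density of $\Sigma$ at a point off its boundary is at most $1/2\pi$ times the length of the radial projection of the boundary onto the unit sphere about that point. A convex plane curve, seen from a point off its plane, projects to a curve of length less than $2\pi$. So all interior densities are less than $2$, and $\Sigma$ is embedded.

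Together with the two planar discs, $\Sigma$ bounds a compact region. Let $N$ be the outward normal. Suppose that $\Sigma$ has genus one.

### Step 1. Reduction to curves of positive curvature

Let $L$ be the Jacobi operator of $\Sigma$, and let $f_1,\dots,f_m$ be a basis of its Dirichlet kernel. Choose a closed arc $I\subset\Gamma_0$ of positive curvature. By unique continuation, the conormal derivatives $\partial_\nu f_l$ are linearly independent on $I$.

Since $\Sigma$ is transverse to $\Pi_0$, we can choose smooth maps $\xi_1,\dots,\xi_m:\Sigma\to\mathbb R^3$ such that:

- their boundary values are parallel to $\Pi_0$ and supported in $I$;
- the matrix $\int_{\partial\Sigma}\langle\xi_j,N\rangle\,\partial_\nu f_l$ is invertible.

A smooth convex curve is a smooth limit of curves of positive curvature, for instance by curve shortening. So there are arbitrarily $C^3$-small smooth maps $\eta:\Sigma\to\mathbb R^3$ such that each $(X+\eta)(\Gamma_i)$ is a positively curved Jordan curve in $\Pi_i$.

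Consider the mean curvature equation
$$H\Bigl(X+\eta+\sum_j t_j\xi_j+fN\Bigr)=0,\qquad t\in\mathbb R^m,\quad f\in C^{2,\alpha}(\Sigma),\quad f|_{\partial\Sigma}=0.$$
Up to a constant factor, its linearization in $(t,f)$ at the origin is $L\bigl(f+\sum t_j\langle\xi_j,N\rangle\bigr)$. This is onto $C^{0,\alpha}(\Sigma)$, by the Fredholm alternative and Green's formula. The implicit function theorem gives solutions $(t,f)\to0$ as $\eta\to0$. They are smooth by elliptic regularity.

The new boundary curves lie in the same planes. They have positive curvature off $I$ by the choice of $\eta$, and on $I$ by continuity. We may therefore assume that both curves have positive curvature.

### Step 2. Completing the Gauss map

Parametrize $\Gamma_i$ by the angle $\theta$ of its outer unit normal $n_i(\theta)$ in $\Pi_i$. Along $\Gamma_i$,
$$N=\cos\phi_i(\theta)\,n_i(\theta)+\sin\phi_i(\theta)\,e_i,\qquad|\phi_i|<\pi/2.$$
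So $N$ maps $\Gamma_i$ diffeomorphically onto the boundary of the closed disc
$$B_i=\{\cos\phi\;n_i(\theta)+\sin\phi\;e_i:\ \phi_i(\theta)\le\phi\le\pi/2\}\subset\mathbb S^2.$$
This disc is star-shaped about its centre $e_i$.

We check that $N$ maps a collar of $\Gamma_i$ to the outside of $B_i$. Let $\mathbf t$ be the unit tangent of $\Gamma_i$, and $k>0$ its curvature. The inward conormal of $\Sigma$ is $\mathbf m=-\sin\phi_i\,n_i+\cos\phi_i\,e_i$. In the basis $(\mathbf t,\mathbf m)$, minimality gives
$$dN=\begin{pmatrix}\lambda&\mu\\ \mu&-\lambda\end{pmatrix},\qquad\lambda=k\cos\phi_i>0.$$
As a tangent vector of $\mathbb S^2$, $\mathbf m$ points into $B_i$. Since $\det(dN\,\mathbf t,\mathbf m)>0>\det(dN\,\mathbf t,dN\,\mathbf m)$, the vector $dN\,\mathbf m$ points out of $B_i$.

Attach disjoint copies of $B_0$ and $B_1$ to $\Sigma$ by means of $N|_{\partial\Sigma}$. This produces a torus $\hat\Sigma$. By the previous paragraph, extending $N$ by the inclusion on each $B_i$ gives a branched covering $N:\hat\Sigma\to\mathbb S^2$. Its branch points lie in the interior of $\Sigma$.

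The area of $B_i$ is $\int(1-\sin\phi_i)\,d\theta$. The geodesic curvature of $\Gamma_i$ in $\Sigma$ is $k\sin\phi_i$. Since $\chi(\Sigma)=-2$, Gauss–Bonnet gives
$$\int_\Sigma|K|=4\pi+\sum_i\int\sin\phi_i\,d\theta.$$
The total area covered is therefore $8\pi$, and the covering has degree two. By Riemann–Hurwitz it has exactly four branch points. Let $\iota$ be its deck involution.

Extend $X$ to $B_i\setminus\{e_i\}$ by making it constant along each meridian. Thus $X(v)$ is the point of $\Gamma_i$ that maximizes $\langle\cdot,v\rangle$. The function $u=\langle X,N\rangle$ extends continuously to $\hat\Sigma$. On $B_i$ it is the support function of $\Gamma_i$.

Away from the branch points and the two centres, use $N$ as a local coordinate. There $X$ is locally Lipschitz and $dX\perp N$. Hence $u$ is locally $C^{1,1}$, and
$$X=\nabla u+uN,\qquad(\Delta+2)u=\operatorname{tr}dX\quad\text{a.e.},$$
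where $\nabla$ and $\Delta$ refer to the round sphere. Minimality of $\Sigma$ and convexity of $\Gamma_i$ give
$$(\Delta+2)u=0\ \text{ on }\Sigma,\qquad(\Delta+2)u\ge0\ \text{ on }B_0\cup B_1.\tag{9}$$

If $p\in B_i$, then $\iota p\notin B_i$, because $N$ is injective on $B_i$ and $p$ is not a branch point. So (8) gives
$$z_i(X(\iota p))>0\qquad\text{for }p\in B_i,\tag{10}$$
whenever $X(\iota p)$ is defined.

### Step 3. The nodal graph

The function $w=u-u\circ\iota$ is odd under $\iota$, so $|w|$ descends to a function $d\ge0$ on $\mathbb S^2$. It is Lipschitz because $X$ is bounded. Applying (10) at the centre of $B_i$ shows that $d(e_i)>0$. Let $\mathcal N=\{d=0\}$.

Suppose $v\in\mathcal N$ is not a branch value, and let $p,\iota p$ be its preimages. Then $\nabla w=X(p)-X(\iota p)$. This vector is nonzero: by embeddedness if both points lie in $\Sigma$, and by (10) otherwise. So $\mathcal N$ is a regular $C^1$ curve near $v$.

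Near a branch point, choose a conformal coordinate $\zeta$ in which $N$ reads $\zeta\mapsto\zeta^2$. Then $\iota(\zeta)=-\zeta$ and
$$dw=\langle X(\zeta)-X(-\zeta),\,dN\rangle.$$
Since $X$ is an immersion, $|dw|$ is comparable to $|\zeta|^2$. Also $w$ solves $\Delta_\zeta w+|dN|^2w=0$. Its leading Taylor term is therefore a nonzero harmonic cubic. So its zero set consists of six half-arcs, which $\iota$ identifies in pairs.

Thus $\mathcal N$ is a graph with four trivalent vertices and six edges, possibly together with finitely many disjoint closed curves. By Euler's formula, $\mathbb S^2\setminus\mathcal N$ has at least $2-4+6=4$ components. Choose two of them, $U_1$ and $U_2$, that contain neither $e_0$ nor $e_1$.

### Step 4. Two disjoint subsolutions

For $v\notin\mathcal N$, label its preimages $p^\pm(v)$ so that $d(v)=u(p^+)-u(p^-)$.

**Claim.** If $p^-(v)\in B_i$, then $v$ and $e_i$ lie in the same component of $\mathbb S^2\setminus\mathcal N$.

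We may assume $v\ne e_i$. Let $p_t\in B_i$ move along the meridian from $p^-(v)$ to the centre, so that
$$N(p_t)=\frac{n_i+te_i}{\sqrt{1+t^2}},\qquad t_0\le t<\infty.$$
Then $X(p_t)$ is a fixed point $x_*\in\Gamma_i$. Put
$$\delta(t)=\sqrt{1+t^2}\,\bigl(u(\iota p_t)-u(p_t)\bigr)=\langle X(\iota p_t)-x_*,\ n_i+te_i\rangle.$$
This function is locally Lipschitz. Since $dX\perp N$, inequality (10) gives
$$\delta'(t)=\langle X(\iota p_t)-x_*,\,e_i\rangle>0\quad\text{a.e.}$$
As $\delta(t_0)>0$ and $d(e_i)>0$, the meridian segment avoids $\mathcal N$. This proves the claim.

Over $U_1$ and $U_2$, the sheet $p^-$ therefore lies in $\Sigma$. By (9),
$$(\Delta+2)d\ge0\qquad\text{on }U_1\cup U_2.$$
Let $d_j$ be the Lipschitz function equal to $d$ on $U_j$ and to $0$ elsewhere. Testing against $(d_j-\epsilon)^+$ and letting $\epsilon\to0$ gives
$$\int_{\mathbb S^2}|\nabla d_j|^2\le2\int_{\mathbb S^2}d_j^2,\qquad j=1,2.$$

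Choose $c>0$ so that $f=d_1-c\,d_2$ has mean zero. Since $U_1\cap U_2=\emptyset$, we have $\int|\nabla f|^2\le2\int f^2$. The first nonzero eigenvalue of $\mathbb S^2$ is $2$, so $f$ is a nonzero linear function. But $f$ vanishes on the open component containing $e_0$. This is a contradiction. ∎

## 6. Proof of Theorem C

The argument follows the two-point method of Andrews [A], Brendle [B] and Andrews–Li [AL]. Here it is applied to pairs of points at the same height.

Since $\chi(\Sigma)=0$, the height has no critical points, and each level set is a Jordan curve in $\mathbb S^2$. We use Section 2 with $\kappa=1$.

Let $p\ne q$ have the same height. Unprimed quantities are evaluated at $p$, and primed ones at $q$. The circle through $F'$ that is tangent to the level curve at $F$ has curvature
$$k(p,q)=-\frac{\langle n,F'\rangle}{1-\langle F,F'\rangle}.$$
Set
$$Q(p,q)=C\,\bigl(k(p,q)-k(p)\bigr).$$
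This function extends continuously by $0$ to the diagonal, and it vanishes at the two boundary heights.

It suffices to prove $Q\le0$. Indeed, if $q$ lies at signed arclength $l$ from $p$, Taylor's formula gives $Q=\frac13k_\sigma(p)\,l+O(l^2)$. So $Q\le0$ forces $k_\sigma=0$.

Suppose instead that $\max Q=c>0$. The maximum is attained at an interior pair with $p\ne q$. Put
$$\Psi=\omega_z+c,\qquad V=Y+cF=\Psi F-Cn,\qquad\Lambda=-\omega_{\sigma\sigma}=\Psi_z+SC.$$
Then
$$Z:=\Psi-\langle V,F'\rangle=(c-Q)(1-\langle F,F'\rangle)\ge0,$$
with equality at the maximizing pair.

Write $\Delta=\partial_\sigma^2+\partial_z^2$. From (1)–(3),
$$
\begin{aligned}
V_\sigma&=\Psi_\sigma F-\omega_\sigma Sn+cC\tau, &\qquad \Delta F&=-(C^2+S^2)F,\\
V_z&=\Lambda F+\omega_\sigma C\tau+cSn, & \Delta\Psi&=-(C^2+S^2)(\Psi-c),
\end{aligned}
$$
and
$$\Delta V=2\Psi_\sigma C\tau+2\Lambda Sn-c(C^2+S^2)F.$$

**The contact configuration.** At the maximizing pair write $F-F'=2\ell e$, with $\ell>0$ and $|e|=1$. Then $\langle F,e\rangle=\ell$. Set $\alpha=\langle n,e\rangle$ and $\beta=\langle\tau,e\rangle$, so that $\ell^2+\alpha^2+\beta^2=1$.

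Since $\langle V,F\rangle=\Psi=\langle V,F'\rangle$, we have $\langle V,e\rangle=0$. That is,
$$\Psi\ell=C\alpha.\tag{11}$$

The open disc $D=\{x\in\mathbb S^2:\langle V,x\rangle>\Psi\}$ misses the level curve and touches it at $F$ and $F'$. Its outer normal at $F$ is $n$. Since $D$ lies on one side of this Jordan curve, its outer normal at $F'$ is $n'$.

The reflection $R$ in $e^\perp$ fixes $V$, preserves $D$, and exchanges $F$ and $F'$. Hence $n'=Rn$ and $\tau'=-R\tau$.

**First derivatives.** Vary the pair by $p=(\sigma+t_1,z+t_2)$ and $q=(\sigma'-t_1,z+t_2)$. At $t=0$,
$$\partial_{t_1}F'=C'R\tau,\qquad\partial_{t_2}F'=S'Rn.$$
The equations $\partial_{t_1}Z=\partial_{t_2}Z=0$ become
$$\langle V_\sigma,e\rangle=0,\qquad2\ell\langle V_z,e\rangle=C(S-S').\tag{12}$$
With (11), they give
$$\langle V_\sigma,R\tau\rangle=cC,\qquad\langle V_z,Rn\rangle=cS-\Psi(S-S').$$
Written out, equations (12) are
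$$\ell\Psi_\sigma=\omega_\sigma S\alpha-cC\beta,\qquad \ell\Lambda=-\omega_\sigma C\beta-cS\alpha+\frac{C(S-S')}{2\ell}.$$
Therefore
$$
\begin{aligned}
-\langle\Delta V,F'\rangle&=4\ell\Psi_\sigma C\beta+4\ell\Lambda S\alpha+c(C^2+S^2)(1-2\ell^2)\\
&=2\Psi S(S-S')-4c(C^2\beta^2+S^2\alpha^2)+c(C^2+S^2)(1-2\ell^2).
\end{aligned}
$$

**Second derivatives.** We have
$$(\partial_{t_1}^2+\partial_{t_2}^2)Z=\Delta\Psi-\langle\Delta V,F'\rangle-2C'\langle V_\sigma,R\tau\rangle-2S'\langle V_z,Rn\rangle+(C'^2+S'^2)\Psi.$$
After substitution, the coefficient of $\Psi$ is
$$-(C^2+S^2)+2(S+S')(S-S')+(C'^2+S'^2)=0.$$
The coefficient of $c$ is
$$2(C^2+S^2)(\alpha^2+\beta^2)-4(C^2\beta^2+S^2\alpha^2)-2(CC'+SS').$$
Using $C^2-S^2=1$, we obtain
$$(\partial_{t_1}^2+\partial_{t_2}^2)Z=-2c\,\bigl(\cosh(\omega+\omega')-\alpha^2+\beta^2\bigr)\le-2c\,\ell^2<0.$$
This is impossible at a minimum of $Z$. Hence $Q\le0$, and every level curve is a circle. ∎

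**Remark.** The same computation gives a short proof of the main theorem of [HKS], starting from the a priori estimates recalled in §2 of that paper. For a complete properly embedded annulus, those estimates bound $\omega$ and its derivatives and give the level curves uniform tubular neighbourhoods. So $Q$ is bounded, and its supremum is attained on an embedded limit of vertical translates. The argument above shows that this supremum is zero.

## References

[A] B. Andrews, *Noncollapsing in mean-convex mean curvature flow*, Geom. Topol. 16 (2012).

[AL] B. Andrews, H. Li, *Embedded constant mean curvature tori in the three-sphere*, J. Differential Geom. 99 (2015).

[BdC] J. L. Barbosa, M. do Carmo, *On the size of a stable minimal surface in $\mathbb R^3$*, Amer. J. Math. 98 (1976), 515–528.

[B] S. Brendle, *Embedded minimal tori in $S^3$ and the Lawson conjecture*, Acta Math. 211 (2013), 177–190.

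[EWW] T. Ekholm, B. White, D. Wienholtz, *Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$*, Ann. of Math. 155 (2002), 209–234.

[H] L. Hauswirth, *Generalized Riemann minimal surfaces examples in three-dimensional manifolds products*, arXiv:math/0507187.

[HKS] L. Hauswirth, M. Kilian, M. U. Schmidt, *Properly embedded minimal annuli in $\mathbb S^2\times\mathbb R$*, arXiv:1210.5953.

[HTW] D. Hoffman, M. Traizet, B. White, *Helicoidal minimal surfaces of prescribed genus*, Acta Math. 216 (2016); arXiv:1508.00064.

[MW] W. H. Meeks III, B. White, *Minimal surfaces bounded by convex curves in parallel planes*, Comment. Math. Helv. 66 (1991), 263–278.

[NST] B. Nelli, R. Sa Earp, E. Toubiana, *Maximum principle and symmetry for minimal hypersurfaces in $\mathbb H^n\times\mathbb R$*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 14 (2015).

[R] A. Ros, *Embedded minimal surfaces: forces, topology and symmetries*, Calc. Var. Partial Differential Equations 4 (1996).

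[RT] H. Rosenberg, E. Toubiana, *Complete minimal surfaces and minimal herissons*, J. Differential Geom. 28 (1988).

[Sc] R. Schoen, *Uniqueness, symmetry, and embeddedness of minimal surfaces*, J. Differential Geom. 18 (1983), 791–809.

[Sh] M. Shiffman, *On surfaces of stationary area bounded by two circles, or convex curves, in parallel planes*, Ann. of Math. 63 (1956), 77–90.

[Tk] V. G. Tkachev, *Support functions of sections of $p$-minimal tubes*, arXiv:2611.29625.

[Tr] M. Traizet, *On minimal surfaces bounded by two convex curves in parallel planes*, Comment. Math. Helv. 85 (2010), 39–71.
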